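\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Classification of ancient noncollapsed anisotropic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Choi-Haslhofer classification of ancient noncollapsed mean curvature flows in $\R^4$ to anisotropic mean curvature flow in every dimension. If the Wulff shape is close to a ball, but otherwise arbitrary, then every nonflat convex ancient noncollapsed solution is a shrinking Wulff cylinder or, up to a Euclidean factor, an oval or a translator. It is determined by a subspace and a convex quadratic polynomial on that subspace, and every small polynomial occurs. For general Wulff shapes we prove the same for asymptotically cylindrical flows under a spectral gap condition. In the bubble-sheet case this condition holds for every smooth uniformly convex norm.

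Neither rotational symmetry nor a monotonicity formula is available for these flows. Our main tool is a nonconcentration estimate for the difference of two arrival times, which treats all tips and singular points at once.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Blowup limits of mean-convex mean curvature flow are ancient and noncollapsed: the inscribed and exterior radii are at least $\alpha/H$ for some $\alpha>0$. Such flows are convex \cite{HK}. In $\R^3$ they were classified by Brendle-Choi \cite{BC} and Angenent-Daskalopoulos-Sesum \cite{ADS2}. In $\R^4$, where whole families of solutions appear, the answer is as follows \cite{CH}.

\begin{theorem}[Choi-Haslhofer]\label{thm_CH}
Modulo rigid motions and scaling, the ancient noncollapsed mean curvature flows in $\R^4$ are the flows $\R^k\times S^{3-k}$, the rotationally symmetric bowls and ovals and their products with a line, a one-parameter family of $\mathbb{Z}_2\times \mathrm{O}_2$-symmetric translators, and a one-parameter family of $\mathbb{Z}_2^2\times\mathrm{O}_2$-symmetric ovals.
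\end{theorem}

Bamler-Lai \cite{BL1,BL2} have since obtained the classification in all dimensions. Every nonflat flow on these lists has a circle symmetry, and the proofs rely on it. We show that the lists nevertheless survive when the equation has no rotational symmetry at all.

Let $W\subset\R^{n+1}$, $n\geq2$, be a smooth convex body with positive curvature and with $0$ in its interior, and let $\gamma$ be its support function. The anisotropic mean curvature flow with Wulff shape $W$ moves $M_t=\partial K_t$ inwards with normal speed
\begin{equation}\label{flow}
\gamma(\nu)\,\mathrm{div}_{M_t}\big(D\gamma(\nu)\big).
\end{equation}
If $W=-W$, this is mean curvature flow in the normed space with unit ball $W$, see \cite{BP}. For each $k$-dimensional subspace $L$, where $0\leq k\leq n-1$, there is the shrinking cylinder
\begin{equation}
K_t=L+\sqrt{-2mt}\;W,\qquad m=n-k.
\end{equation}
We call a convex ancient solution \emph{noncollapsed} if its inscribed radius is at least $\alpha/H$, and \emph{asymptotically $k$-cylindrical} if all its tangent flows at $-\infty$ are such cylinders. An \emph{oval} is a compact convex ancient solution that is asymptotically $k$-cylindrical for some $k\geq 1$.

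\begin{theorem}[classification]\label{thm_main}
Let $W$ lie in a sufficiently small $C^\infty$-neighborhood of the unit ball of $\R^{n+1}$. Then, up to scaling and space-time translation, every nonflat convex ancient noncollapsed solution of \eqref{flow} is one of the flows $\cM(L,A,b)$ of Theorem \ref{thm_cyl} below. Here $L$ is a subspace of dimension at most $n-1$, $A\geq 0$ is a quadratic form on $L$, and $b\in\ker A$. The flow $\cM(L,A,b)$ is
\begin{itemize}
\item the cylinder with axis $L$, if $A=0$ and $b=0$,
\item the product of $\ker A$ with an oval, if $A\neq0$ and $b=0$,
\item the product of $\ker A\cap b^\perp$ with a translator that contains no line and has velocity $-b/|b|^2$, if $b\neq0$.
\end{itemize}
\end{theorem}

If $W$ is the ball, then by uniqueness $\cM(L,A,b)$ is invariant under every orthogonal map that preserves $(L,A,b)$. For $n=3$ this gives the symmetry groups of Theorem \ref{thm_CH}. The two families there correspond to $\dim L=2$, with $A$ of rank one and $b\neq 0$, and with $A$ of rank two.

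Theorem \ref{thm_main} comes from a result that is not perturbative. On the unit sphere of $L^\perp$, with round metric $g$, consider the Hilbert operator
\begin{equation}
\Delta_L\varphi=\tr\big[(\nabla^2\gamma+\gamma g)^{-1}(\nabla^2(\gamma\varphi)+\gamma\varphi g)\big]-m\varphi .
\end{equation}
The lowest eigenvalues of $-\Delta_L$ are $0$ and $m$. Let $\lambda(L)$ be the next one. We say that $W$ is \emph{$k$-stable} if $\lambda(L)>2m$ for all $k$-planes $L$. For the ball, $\lambda(L)=2m+2$.

\begin{theorem}[asymptotically cylindrical flows]\label{thm_cyl}
Suppose that $W$ is $k$-stable. There is an $\eps_0>0$ such that the following holds.
\begin{enumerate}
\item For every $k$-plane $L$, every quadratic form $A\geq0$ on $L$ and every $b\in L$ with $|A|+|b|<\eps_0$, there is exactly one convex ancient flow $\cM(L,A,b)$ that is close to a cylinder at all scales $\geq1$ and has the data $(L,A,b)$. It is noncollapsed, has a unique cylindrical tangent flow at $-\infty$, and its arrival time depends Lipschitz continuously on the data.
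\item Up to scaling and space-time translation, every convex asymptotically $k$-cylindrical flow equals some $\cM(L,A,b)$ with $Ab=0$.
\item If $Ab=0$, then $\cM(L,A,b)$ is of the type listed in Theorem \ref{thm_main}.
\end{enumerate}
\end{theorem}

The data are read off at unit scale: $L$ is the axis of the best-fitting cylinder, and $b$ and $A$ are Gaussian averages of the first and second derivatives of the arrival time along $L$. The precise definitions are in Section \ref{sec_linear}.

The case at the heart of \cite{CH} is that of bubble-sheets, where the cross-section is a curve. There we need no closeness to the ball.

\begin{corollary}[bubble-sheets]\label{cor_bubble}
If $W=-W$, then the conclusions of Theorem \ref{thm_cyl} hold for $k=n-1$.
\end{corollary}

Some spectral condition is needed. If $\lambda(L)<2m$, then the unstable manifold of the cross-section contains further convex ancient flows, and for $m\geq2$ this happens for suitable smoothings of a cube, see \cite{KM}. We do not classify flows for such $W$. Also, convexity is a hypothesis throughout. For mean curvature flow it follows from noncollapsing, and in \cite{BL2} even from the cylindrical asymptotics alone.

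\subsection{The classification program}
The families in Theorem \ref{thm_CH} were constructed by Hoffman-Ilmanen-Martin-White \cite{HIMW} and Du-Haslhofer \cite{DH1}, and the proof in \cite{CH} builds on \cite{CDDHS,CHH1,CHH2,DH2}. Bamler-Lai parametrize the flows by a matrix and a vector that are defined through asymptotic expansions at $-\infty$, and they show that this is a homeomorphism. Our $(A,b)$ is a finite-scale counterpart of their invariants. Other recent approaches are in \cite{CDZ,CH2}. For fully nonlinear speeds, Cogo-Lynch-Vi\v{c}\'anek Mart\'inez \cite{CLV} classified the noncompact uniformly two-convex solutions, and Sheng-Zhu \cite{SZ} characterized noncollapsing. All of these works concern rotationally invariant equations. In the plane, the flow \eqref{flow} goes back to Gage \cite{Gage}.

\subsection{The nonconcentration estimate and its consequences}
The usual difficulty is to control the tips, which lie far outside the region where the flow is a graph over the cylinder. We work with the arrival time $U$, a convex function on all of $\R^{n+1}$. Tips and singular points then lie in a thin tube around the axis, where $|DU|$ is small. Theorem \ref{thm_noncon} (nonconcentration) says that inside such a tube the difference of two solutions is controlled by its values outside, up to a small relative error. Consequently, normalized differences converge \emph{uniformly} to Jacobi fields of the cylinder.

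To prove the estimate we compare one flow with the inner parallel surfaces of the other. These are strict barriers, with a gain that is large exactly where the curvature is large. Taking suprema over balls is a device of Caffarelli \cite{Caf}. The gain is a nonlinear version of the weight $H-c$ of Brendle-Choi \cite{BC}. The use of a nonconcentration estimate near a singular axis, and the blowup scheme of Section \ref{sec_diff}, go back to Simon \cite{Sim1,Sim2}.

\subsection{Outline of the proofs}
The Jacobi fields of at most roughly quadratic growth form a finite-dimensional space. Two flows near a cylinder differ by at most a multiple of their difference in these modes, which gives uniqueness. Next, as in \cite{ADS1,DH2}, the quadratic mode obeys a Riccati law. Its sign comes from an exact computation for envelopes of Wulff shapes. This yields an a priori estimate, and existence follows by a degree argument in the spirit of \cite{DH1,HIMW}. Since no variable can be removed by symmetry, the degree argument runs over all low modes together.

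\medskip
\noindent\textbf{Structure of the paper.} Section \ref{sec_prel} proves a universal Hessian bound, and Section \ref{sec_noncon} the nonconcentration estimate. Section \ref{sec_linear} describes the linearized equation. Section \ref{sec_diff} proves uniqueness, Section \ref{sec_dyn} the a priori estimate, and Section \ref{sec_exist} existence. Section \ref{sec_concl} completes the classification.

\section{Notation and preliminaries}\label{sec_prel}

Let $\gamma^\circ$ be the gauge of $W$, and set $a(p)=\gamma(p)D^2\gamma(p)$. This matrix is $0$-homogeneous and nonnegative, with kernel $\R p$. The speed \eqref{flow} is the contraction of $a(\nu)$ with the second fundamental form.

\begin{convention}[constants]
The constants $c,C$ depend only on $W$ and on the exponent $d$ fixed in Section \ref{sec_linear}. In arguments by contradiction the Wulff shapes may vary along the sequence and converge smoothly. Thus all constants are locally uniform in $W$.
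\end{convention}

For the level set equation $u_t=a(Du):D^2u$ we use existence and stability of viscosity solutions \cite{CGG}. We also use two results of \cite{GGIS}: the comparison principle holds for uniformly continuous data of at most linear growth, and convex Lipschitz data stay convex. A \emph{convex flow} is the level set flow of a closed convex set with nonempty interior. The following facts are standard.

\begin{enumerate}
\item[(F1)] If $B_r(x)\subset K_t$, then $B_{r/2}(x)\subset K_{t+cr^2}$. Hence, if the flow contains $B_r(0)$ up to time $t$ and $x\in K_t$, then $x/2\in K_{t+cr^2}$.
\item[(F2)] As long as $B_r(x)\subset K_t$, the boundary is locally a graph with bounded slope that solves a uniformly parabolic quasilinear equation. By \cite{LSU} it is smooth, and its curvature and all derivatives are bounded in $B_\ell(x)$ in terms of $r$, $\ell$ and a lower bound for the elapsed time.
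\item[(F3)] A smooth convex solution is a convex flow, since it is trapped between the flows of slight dilates of any time slice. In particular, it can be continued until its interior vanishes.
\end{enumerate}

We call $U(x)=-\sup\{t: x\in K_t\}$ the arrival time, and write $K(T)=K_{-T}=\{U\leq T\}$. It is a viscosity solution of
\begin{equation}\label{eq}
a(DU):D^2U=1 .
\end{equation}
By (F1), its set of minima has empty interior. A continuous function $V:\R^{n+1}\to\R$ is a \emph{solution below level $S$} if its sublevel sets below $S$ form a convex flow. Parabolic rescaling corresponds to $V_\rho(x)=\rho^{-2}V(\rho x)$. Let $\cS$ be the set of finite arrival times of convex ancient flows that satisfy $U\leq C_U(1+|x|^2)$.

The next lemma is the anisotropic form of an observation of Evans-Spruck \cite{ES}.

\begin{lemma}[concavity]\label{lem_conc}
If a convex flow starts from $K(S)$, then $\sqrt{S-U}$ is concave on $K(S)$. For ancient flows $U$ is convex.
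\end{lemma}

\begin{proof}
Let $0$ be interior to $K(S)$, and let $u$ be the solution whose initial value is the gauge of $K(S)$. By scaling, $\{u(\cdot,1)\leq 1/s\}=s^{-1}K(S-s^2)$. Given $s_0,s_1>0$ with mean $s$, apply the convexity of $u(\cdot,1)$ with weights $s_i/2s$. This gives $\frac12(K(S-s_0^2)+K(S-s_1^2))\subset K(S-s^2)$. For the second assertion let $S\to\infty$.
\end{proof}

In particular, $U$ is locally Lipschitz where it is finite and less than $S$. So the speed is positive, and away from its minima $U$ is smooth with $DU\neq0$.

\begin{lemma}[quadratic growth]\label{lem_growth}
A nonflat convex ancient flow that is noncollapsed or asymptotically cylindrical has its arrival time in $\cS$.
\end{lemma}

\begin{proof}
In the second case $B_{c\sqrt T}\subset K(T)$ for large $T$. In the first case let $r=|DU(x)|$, which is comparable to $1/H$. With constants depending on the flow, the inscribed ball and (F1) give $U(x-cr\nu)\leq U(x)-c'r^2$. Since $U$ lies above an affine function, $|DU|^2\leq C(1+|x|+|U|)$ wherever $U$ is large and finite. Integrating along rays proves the assertion.
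\end{proof}

The converse holds with a universal constant. The first step below follows Wang \cite{Wang}, see also \cite{BLL,SZ}. The second follows Haslhofer-Kleiner \cite{HK}.

\begin{proposition}[Hessian bound]\label{prop_hess}
There is a constant $\Lambda$ such that every $U\in\cS$ is $C^{1,1}$ with $0\leq D^2U\leq\Lambda$. In particular, the flow is noncollapsed.
\end{proposition}

\begin{proof}
\emph{Step 1: thickness.} Normalize $U(0)=0$, and let $\iota(\rho)$ be the inradius of $K(\rho^2)\cap B_\rho$. We claim that $\iota(\rho)\geq c\rho$ for all $\rho$. It suffices to find $\ell>1$ such that $\iota(\ell)\leq\frac\ell2\iota(1)$ whenever $\iota(1)$ is small, since iterating this would contradict quadratic growth. So consider a sequence with $\iota(1)\to0$. Then $K(1)$ subconverges to a convex subset of a hyperplane, say of $\{x_{n+1}=0\}$.

The limit is the whole hyperplane. Otherwise we may assume that it lies in $\{x_1\leq D\}$, where $D\geq0$. Put $r=4(D+4)$. In $\bar B_r$ we have $K(1)\subset\{|x_{n+1}|\leq w,\ x_1\leq D+1\}$ with $w\to0$. On this set the function
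\[
\psi=x_1+x_{n+1}^2/w-|x|^2/4r
\]
satisfies $\partial_1\psi\geq\frac12$ and $|D\psi|\leq4$, hence $a(D\psi):D^2\psi\geq 2c/w$. Moreover $\psi<-1$ on $K(1)\cap\partial B_r$. By comparison, $K(1-s)\cap B_r\subset\{\psi<D+3-cs/w\}$ as long as the right hand side is at least $-1$. So the origin leaves the flow after a time $O(w)$, contradicting $0\in K(0)$.

Thus, for fixed $\ell$ and far out in the sequence, $K(1)$ contains an $n$-disk of radius $4\ell$ whose center tends to $0$. Use coordinates $(x',x_{n+1})$ adapted to this disk. The set $K(\ell^2)$ contains a point at height at least $w=\iota(\ell)$ over the concentric disk of radius $2\ell$, on one of its two sides. By convexity it contains the region between the disk and the graph of
\[
\tfrac{w}{5}\,e^{-Cs/\ell^2}\big(1-|x'|^2/\ell^2\big)^2,\qquad |x'|\leq \ell,
\]
at $s=0$. For large $C$ this graph is a strict subsolution, and the disk stays inside the flow. So the region lies in $K(\ell^2-s)$ for $s\leq\ell^2-1$. It follows that $\iota(1)\geq c\min\{w,1\}$, with $c$ independent of $\ell$. Taking $\ell=2/c$ proves the claim.

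\emph{Step 2: halfspaces.} Consider a sequence with $U(0)=0$, $DU(0)=re_{n+1}$ and $r\to\infty$. By convexity $K(T)\subset\{x_{n+1}\leq T/r\}$. By Step 1 and (F2), the flows subconverge smoothly for $T>0$. The limit lies in $\{x_{n+1}\leq0\}$ and contains $0$. By the strong maximum principle it is a static slab or halfspace, and Step 1 excludes the slab. Hence, by (F1), there are $r_0$ and $\ell$ such that $K(0)\supset B_1(-\ell e_{n+1})$ whenever $r=r_0$. After scaling this applies at every point that is not a minimum.

At such a point the speed is $1/r_0$, so (F2) and the implicit function theorem give $|D^2U|\leq\Lambda$. The ball and (F1) also give $|DU|^2\leq C(U-\inf U)$. So $DU$ extends continuously by zero to the convex set of minima, and $U\in C^{1,1}$. Finally, $D^2U\leq\Lambda$ provides an inscribed ball of radius $|DU|/\Lambda$.
\end{proof}

Consequently, any sequence in $\cS$ with bounded $1$-jets at the origin subconverges in $C^1_{\mathrm{loc}}$ to an element of $\cS$.

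\section{Nonconcentration}\label{sec_noncon}

In this section, we show that the difference of two solutions cannot concentrate where one of them has small gradient.

\begin{theorem}[nonconcentration]\label{thm_noncon}
Let $U\in\cS$, and let $V$ be continuous on $B=\bar B_{2\ell}(x_0)$. Suppose that $V$ is the arrival time of a convex flow on an open set $\Omega\subset B$. Put $\omega=\sup_B|V-U|$ and $M=\sup_\Omega|DU|$. Then, for either sign,
\begin{equation}
\pm(V-U)(x_0)\leq\sup_{B\setminus\Omega}\pm(V-U)+C\omega\Big(\frac M\ell+\frac{\omega}{\ell^2}\Big).
\end{equation}
\end{theorem}

\begin{proof}
By scaling assume $\ell=1$ and $x_0=0$. We may assume that $0\in\Omega$, that $\omega>0$, and that $M+\omega$ is small, since otherwise the estimate is trivial. Let $(U_1,U_2)$ be $(U,V)$ or $(V,U)$. Put $\psi=2\omega|x|^2$ and $\sigma=C_1\omega$, with $C_1$ large. Maximize
\[
U_1(x')-U_2(x)-\psi(x)
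\]
over $|x|\leq1$ and $|x'-x|\leq\sigma$, with the argument of $V$ restricted to $\bar\Omega$. The maximum is at least $(U_1-U_2)(0)$. Suppose it is attained with $|x|=1$, or with the argument of $V$ on $\partial\Omega$. Moving the argument of $U$ to that of $V$ shows that it is at most $\sup_{B\setminus\Omega}(U_1-U_2)+\sigma(M+\Lambda\sigma)$, as desired. It remains to exclude all other maxima.

At such a maximum, $x'$ is a local maximum of $U_1$ on $\bar B_\sigma(x)$, so it is not a minimum of $U_1$. Hence $x'=x+\sigma\nu$ and $DU_1(x')=r\nu$ for a unit vector $\nu$ and some $r>0$. Let $X=D^2U_1(x')$, and let $\Pi$ be the projection to $\nu^\perp$. Since the ball touches the convex level set from inside, $0\leq\Pi X\Pi\leq r/\sigma$. Together with $a(\nu):X=1$ this gives
\[
r\geq c\sigma,\qquad |\Pi X\Pi|\geq c .
\]
Consider the smooth function
\[
\phi(x+v)=U_1\Big(x+v+\sigma\frac{\nu+\zeta}{|\nu+\zeta|}\Big),\qquad\zeta=\frac{\Pi Xv}{r}.
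\]
Then $\phi-U_2-\psi$ has a local maximum at $x$. There we have $D\phi=r\nu$ and
\[
D^2\phi(v,v)=X(v+\sigma\zeta,v+\sigma\zeta)-\sigma r|\zeta|^2\geq X(v,v)+\frac\sigma r|\Pi Xv|^2 .
\]
Therefore
\begin{equation}\label{gain}
a(\nu):D^2\phi\geq1+c\sigma/r .
\end{equation}
Put $p=r\nu-D\psi(x)$. For large $C_1$ we have $|p|\geq r/2$ and $|a(p)-a(\nu)|\leq C\omega/r$.

If $U_1=U$, then $r\leq1$ and $|D^2\phi|\leq C$ by Proposition \ref{prop_hess} (Hessian bound). The viscosity inequality for $V$ reads $a(p):(D^2\phi-D^2\psi)\leq1$. If $U_2=U$, then $DU(x)=p$, so $r\leq2$ and $U$ is smooth near $x$. In this case $a(p):D^2U=1$, $|D^2U|\leq C$ and $D^2U\geq D^2\phi-D^2\psi$. In both cases we obtain $a(\nu):D^2\phi\leq1+C\omega/r$, with $C$ independent of $C_1$. For large $C_1$ this contradicts \eqref{gain}.
\end{proof}

\section{Linear analysis on Wulff cylinders}\label{sec_linear}

In this section, we compute the linearized equation, find its low modes, and define the data $(L,A,b)$.

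The arrival time of the cylinder with axis $L$ is $Z_L(x)=\min_{y\in L}\gamma^\circ(x-y)^2/2m$. Let $\cZ_k$ be the set of these functions with $\dim L=k$. We call them centered cylinders. A general cylinder is $Z_L(\cdot-x_0)+t_0$ with $x_0\in L^\perp$. Away from $L$ we use the coordinates
\begin{equation}
x=y+\sqrt{2mT}\,D\gamma(\nu),\qquad y\in L,\quad T>0,\quad\nu\in S^n\cap L^\perp .
\end{equation}
Then $Z_L=T$ and $DZ_L=\sqrt{2T/m}\;\nu/\gamma(\nu)$.

Let $\varsigma$ be the probability measure proportional to $\gamma\det(\nabla^2\gamma+\gamma g)\,d\nu$. By Hilbert's theorem, see \cite{KM}, the operator $-\Delta_L$ is self-adjoint with respect to $\varsigma$. Its kernel consists of the constants, its first nonzero eigenvalue is $m$, and the corresponding eigenspace is spanned by the components of $\nu/\gamma$. In particular, $\lambda(L)$ depends continuously on $L$ and $W$.

\begin{lemma}[planar cross-sections]\label{lem_planar}
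If $m=1$ and $W=-W$, then $\lambda(L)>2$.
\end{lemma}

This is the strict local form of the planar log-Brunn-Minkowski inequality, c.f. \cite{Gage,KM}. We include a proof.

\begin{proof}
Let $\varphi$ be an even or odd eigenfunction with eigenvalue $\lambda>1$. Then $u=\gamma\varphi$ solves
\[
u''+u+(\lambda-1)\frac{\gamma''+\gamma}{\gamma}\,u=0.
\]
By Sturm comparison $u$ vanishes in two independent directions. The equation is invariant under linear maps of the plane, acting on $1$-homogeneous extensions. So we may assume $u(\pm e_i)=0$ and $\gamma(e_i)=1$ for $i=1,2$.

On the first quadrant the Dirichlet Green's function of $-\partial^2-1$ has the diagonal values $\nu_1\nu_2$. Taking the trace gives $(\lambda-1)^{-1}<\int\nu_1\nu_2/\gamma\,ds$. The integral is over the arc of the cross-section with normals in that quadrant, which runs from $(1,s_1)$ to $(s_2,1)$ with $|s_i|<1$. Let $z$ be the midpoint of the chord. Then $\gamma(\nu)\geq\nu\cdot z$, and $\nu_1\nu_2/(\nu\cdot z)$ is concave and $1$-homogeneous. By Jensen's inequality the integral is at most $(1-s_1)(1-s_2)/(1-s_1s_2)$. The adjacent quadrant gives the bound $(1+s_1)(1+s_2)/(1-s_1s_2)$. The product of these two numbers is at most $1$, so $\lambda>2$.
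\end{proof}

Write $\cL w$ and $Q(w)$ for the linear and the quadratic term in the expansion of $a(DU):D^2U$ at $U=Z_L+w$.

\begin{lemma}[linear and quadratic terms]\label{lem_operator}
There are positive definite matrices $a_L(\nu)$ such that
\begin{equation}
\cL=\partial_T+a_L(\nu):D_y^2+\frac{1}{2mT}\Delta_L .
\end{equation}
For $b\in L$ we have $2T\int Q(b\cdot y)\,d\varsigma=\bar a(b,b)$, where $\bar a$ is positive definite.
\end{lemma}

\begin{proof}
For flows that are invariant along $L$, the support function of the cross-section satisfies $h_T=\gamma\tr[(\nabla^2\gamma+\gamma g)(\nabla^2h+hg)^{-1}]$. Put $h=\gamma(\sqrt{2mT}+\varphi)$. Linearizing gives $2mT\varphi_T=-\Delta_L\varphi-m\varphi$, and the variation of the arrival time is $w=-\sqrt{2T/m}\,\varphi$. This proves the formula for $\cL$ on functions that are independent of $y$.

The differential of such a function lies in $L^\perp$. For $v\in L^\perp$, the vector $a(\nu)v$ is tangent to the $\nu$-coordinate surfaces, so it is annihilated by $dy$. Hence $\cL$ has no mixed second derivatives, and $a_L=a(dy,dy)>0$.

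It remains to compute $\cL$ and $Q$ on $b\cdot y$. Consider
\[
U^b(x)=\min_{y\in L}\big(b\cdot y+\gamma^\circ(x-y)^2/2m\big)=T+b\cdot y+\varphi_b(\nu)+O(|b|^3).
\]
The second order term $\varphi_b$ depends only on $\nu$, by scaling and translation. The Legendre transform of $U^b$ is $\frac m2\gamma(p)^2$, restricted to the affine space $b+L^\perp$. So $D^2U^b$ is the inverse of the restriction to $L^\perp$ of $m(a+D\gamma\otimes D\gamma)$, evaluated at $p=DU^b$. It follows that
\[
a(p):D^2U^b=\frac1m\Big(m+1-\frac1{1+s}\Big),\qquad s=\min\{a(p)(v,v):v\in L^\perp,\ D\gamma(p)\cdot v=1\}.
\]
Since $\ker a(p)=\R p$, the number $s$ is comparable to $|b|^2/|p|^2$. Comparing terms gives $\cL(b\cdot y)=0$ and $\cL\varphi_b+Q(b\cdot y)\geq c|b|^2/T$. Integration against $\varsigma$ removes $\cL\varphi_b$.
\end{proof}

\begin{convention}[exponent]
From now on $W$ is $k$-stable. We fix $d\in(2,2.1)$ with $d<\min_L\lambda(L)/m$, and set
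\[
\|w\|_e=\sup\,(1+|x|)^{-e}|w(x)|,\qquad \|w\|=\|w\|_d .
\]
\end{convention}

The function $(1+(|y|^2+C(S-T))/S)^{e/2}$ is a supersolution of $\cL$ for large $C=C(e)$. So solutions of $\cL Y=0$ with polynomial growth obey the following maximum principle:
\begin{equation}\label{maxp}
|Y|\leq\big(1+\tfrac{|y|}{\sqrt S}\big)^e\ \text{ at } T=S\quad\Longrightarrow\quad|Y|\leq C(e)\big(1+\tfrac{|y|}{\sqrt S}\big)^e\ \text{ for }T\leq S.
\end{equation}
For a quadratic form $A$ on $L$, let $\psi_A(\nu)$ solve $(1+\frac1{2m}\Delta_L)\psi_A=-a_L:A$. This is possible because $2m$ is not an eigenvalue. Let $\cP=\cP(Z_L)$ be the space of functions
\begin{equation}\label{modes}
p=c_0+b\cdot y+\tfrac12A(y,y)+T\psi_A(\nu)+(\beta_0+B_0y)\cdot DZ_L ,
\end{equation}
where $\beta_0\in L^\perp$ and $B_0:L\to L^\perp$ is linear. They are continuous on $\R^{n+1}$, and are sums of homogeneous functions of degrees $0$, $1$ and $2$.

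\begin{lemma}[low modes]\label{lem_low}
If $\cL w=0$ away from $L$ and $|w|\leq C(1+|x|)^d$, then $w\in\cP$.
\end{lemma}

\begin{proof}
Interior estimates give $|D_y^3w|\leq CS^{(d-3)/2}(1+|y|/\sqrt S)^d$ at $T=S\geq1$. Apply \eqref{maxp} and let $S\to\infty$. This shows that $w$ is a polynomial of degree at most two in $y$.

Solutions that are independent of $y$ are sums of terms $T^{\lambda/2m}\varphi_\lambda(\nu)$, where $\varphi_\lambda$ is an eigenfunction. The quadratic coefficient of $w$ is such a solution and is $O(T^{(d-2)/2})$, so it is a constant $A$. The linear coefficient, and the constant coefficient minus $T\psi_A$, are such solutions and are $O(T^{d/2})$. Since $d<\lambda(L)/m$, they involve only the eigenvalues $0$ and $m$.
\end{proof}

Let $\mu$ be the product of $\varsigma$, the standard Gaussian measure on $L$, and a fixed smooth probability density supported in $1<T<2$. Define $J=(\mathsf c,\beta,B,b,A)$ by
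\begin{gather*}
\mathsf c(w)=\int w\,d\mu,\qquad\beta(w)=\int w\,\frac\nu\gamma\,d\mu,\qquad B(w)=\int D_yw\otimes\frac\nu\gamma\,d\mu,\\
b(w)=\int D_yw\,d\mu,\qquad A(w)=\int D_y^2w\,d\mu .
\end{gather*}
For a general cylinder we translate $\mu$ and $\cP$ by $x_0$. Integrating by parts, these functionals are given by Schwartz kernels that depend smoothly on the cylinder. Since $\int\nu/\gamma\,d\varsigma=0$, the values $b(p)$ and $A(p)$ are the coefficients in \eqref{modes}, and $B(p)=0$ if and only if $B_0=0$. Thus $J$ is injective on $\cP$, and $(\mathsf c,\beta,b)$ is injective on the modes of degree at most one.

The variations of $Z_L$ through cylinders are exactly the modes with $b=0$ and $A=0$. Hence the implicit function theorem assigns to every $V$ that is close to $\cZ_k$ in $\|\cdot\|$ a unique nearby \emph{adapted cylinder} $Z$, for which $\mathsf c$, $\beta$ and $B$ vanish on $V-Z$. It depends Lipschitz continuously on $V$. We write $q(V)=(b,A)$ for the two remaining functionals, and $|q|=|b|+|A|$. Moving a cylinder $Z$ by an amount $h$ changes $(b,A)(V-Z)$ by
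\begin{equation}\label{frame}
O\big(h(h+\|V-Z\|)\big).
\end{equation}

We say that $V$ is \emph{$\delta$-cylindrical up to scale $R$} if $\dist(V_\rho,\cZ_k)\leq\delta$ for $1\leq\rho\leq R$. We omit the scale if $R=\infty$. The flow $\cM(L,A,b)$ of Theorem \ref{thm_cyl} is the $\delta$-cylindrical $U\in\cS$ with adapted cylinder $Z_L$ and $q(U)=(b,A)$, for a fixed small $\delta$.

\section{Differences of solutions}\label{sec_diff}

In this section, we show that the low modes control the difference of two solutions.

\begin{lemma}[away from the axis]\label{lem_off}
Let $O'\Subset O\Subset\R^{n+1}\setminus L$. If $U$ and $V$ are arrival times of convex flows that are sufficiently close to $Z_L$ in $C^0(O)$, then $\|U-V\|_{C^j(O')}\leq C(j,O',O)\sup_O|U-V|$.
\end{lemma}

\begin{proof}
By (F2) and interpolation, both flows are locally graphs that are smoothly close to the cylinder. The difference of the graph functions solves a linear uniformly parabolic equation with controlled coefficients. It equals $U-V$ up to a controlled positive factor and a controlled change of variables. Now apply the Schauder estimates.
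\end{proof}

\begin{proposition}[linearization]\label{prop_lin}
Let $U^i\in\cS$, and let $V^i$ be solutions below levels $S_i\to\infty$. Suppose that both sequences converge locally uniformly to $Z_L$, and that $\|V^i-U^i\|\leq\eps_i\to0$. Then $w_i=(V^i-U^i)/\eps_i$ subconverges to some $p\in\cP$, locally uniformly on $\R^{n+1}$ and smoothly away from $L$. If the $U^i$ are cylinders, then $A(p)\geq0$.
\end{proposition}

\begin{proof}
Convergence to some $p\in\cP$ away from $L$ follows from Lemma \ref{lem_off} (away from the axis) and Lemma \ref{lem_low} (low modes). Let $x_0$ lie in a compact set, and let $\ell$ be small. Apply Theorem \ref{thm_noncon} (nonconcentration) with $\Omega=B_{2\ell}(x_0)\cap\{\dist(\cdot,L)<\ell^2\}$. For large $i$ we have $M\leq C\ell^2$ and $\omega\leq C\eps_i$. Hence
\[
|w_i-p|(x_0)\leq\operatorname{osc}_{B_{2\ell}(x_0)}p+C\ell+o(1)
\]
uniformly in $x_0$. Letting $\ell\to0$ gives locally uniform convergence.

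If $U^i$ is a cylinder, then $w_i$ has convex sublevel sets on segments parallel to its axis. The same then holds for $p$, so $A(p)\geq0$.
\end{proof}

\begin{theorem}[uniqueness estimate]\label{thm_uniq}
For small $\delta$ the following holds. Let $U,V\in\cS$ be $\delta$-cylindrical and within distance $\delta$ of $Z_L$. Then
\begin{equation}\label{uniq1}
\|U-V\|\leq C|J(U-V)|.
\end{equation}
If $U-V=O(|x|^{3/2})$, then also
\begin{equation}\label{uniq2}
\|U-V\|_{3/2}\leq C|(\mathsf c,\beta,b)(U-V)| .
\end{equation}
\end{theorem}

\begin{proof}
Let $e=d$ or $e=3/2$, respectively. Suppose there are counterexamples with $\delta_i\to0$, for which $\eps_i=\|U^i-V^i\|_e>0$ and the right hand side is $o(\eps_i)$. Choose $x_i$ with $|U^i-V^i|(x_i)\geq\frac12\eps_i\rho_i^e$, where $\rho_i=1+|x_i|$.

If $\rho_i$ stays bounded along a subsequence, then $\eps_i\to0$. By Proposition \ref{prop_lin} (linearization), $(U^i-V^i)/\eps_i$ subconverges to some $p\in\cP$, and $p\neq0$ by uniform convergence. If $e=3/2$, then $p$ has degree at most one. By dominated convergence the functionals in question vanish on $p$, a contradiction.

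If $\rho_i\to\infty$, put $\hat\eps_i=\eps_i\rho_i^{e-2}$. Then
\[
|U^i_{\rho_i}-V^i_{\rho_i}|\leq\hat\eps_i(\rho_i^{-1}+|x|)^e,\qquad|U^i_{\rho_i}-V^i_{\rho_i}|(x_i/\rho_i)\geq\hat\eps_i/2 .
\]
The rescaled solutions subconverge to centered cylinders $Z$ and $Z'$, so $\hat\eps_i$ is bounded and $|Z-Z'|\leq C|x|^e$. By homogeneity $Z=Z'$, and hence $\hat\eps_i\to0$. Now Proposition \ref{prop_lin} gives a nonzero $p\in\cP(Z)$ with $|p|\leq|x|^e$ on $\R^{n+1}$. This is impossible, because $e$ is not an integer.
\end{proof}

\section{Dynamics of the quadratic mode}\label{sec_dyn}

In this section, we prove that the data at unit scale control all larger scales. We allow flows that are not ancient, as needed in Section \ref{sec_exist}.

\begin{proposition}[Riccati step]\label{prop_step}
Let $V$ be a solution below level $R^2/2$, where $R\leq\infty$, that is close to $\cZ_k$. Let $Z$ be its adapted cylinder, and suppose $\|V-Z\|\leq\eps$. Let $(L,A,b)$ and $(L',A',b')$ be the data of $V$ and of $V_2$. Then, as $\eps\to0$ and $R\to\infty$,
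\begin{align}
\tr A'&\leq\tr A-c|A|^2+o(\eps^2)+C\eps R^{-1/2},\label{stepA}\\
|b'-b/2|+|L'-L|&\leq C(\eps^2+\eps R^{-1/2}).\label{stepb}
\end{align}
\end{proposition}

\begin{proof}
Translate so that $Z$ is centered, put $w=V-Z$, and argue along a sequence. By Proposition \ref{prop_lin} (linearization) we have $w/\eps\to p\in\cP$. Since $B(p)=0$, the only derivative of $p$ that depends on $y$ is $D_yp=A(p)y+b(p)$. Hence $Q(p)$ is a polynomial of degree at most two in $y$, and Lemma \ref{lem_operator} (linear and quadratic terms) gives
\begin{equation}\label{Qp}
2T\int D_y^2Q(p)\,d\varsigma=2A(p)\,\bar a\,A(p).
\end{equation}

\emph{Step 1: higher derivatives.} Put $S=\min\{\eps^{-4},R^2/10\}$ and $\langle y\rangle=1+|y|/\sqrt T$. Consider the region where $1\leq T\leq S$ and $\langle y\rangle\leq 2\eps^{-1/10}$. Since $d<2.1$, we have $|w|\leq C\eps^{1/2}T$ near this region. So Lemma \ref{lem_off} (away from the axis), rescaled and translated along $L$, gives
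\[
|D^jw|\leq C\eps T^{(d-j)/2}\langle y\rangle^d .
\]
Let $\tilde w$ be $w$ multiplied by a smooth cutoff function of $\eps^{1/10}y/\sqrt T$ that equals $1$ near $0$ and is supported in this region. Where the cutoff is not constant, $\eps^2\langle y\rangle^{20}\geq c$. Therefore
\begin{equation}\label{source}
|D_y^j\cL\tilde w|\leq C\eps^2T^{d-2-j/2}\langle y\rangle^{23}\qquad(j\leq4),
\end{equation}
and $\cL\tilde w/\eps^2\to-Q(p)$ smoothly on compact sets.

Let $j=3$ or $j=4$. Then the power of $T$ in \eqref{source} is integrable, and $D_y^jQ(p)=0$. At $T=S$ we have $|D_y^j\tilde w|\leq C(\eps^{5/2}+\eps R^{-1/2})\langle y\rangle^d$. Duhamel's formula, \eqref{maxp} and dominated convergence now yield
\begin{equation}\label{high}
|D_y^3\tilde w|+|D_y^4\tilde w|\leq\big(o(\eps^2)+C\eps R^{-1/2}\big)\langle y\rangle^{24}\qquad(1\leq T\leq8).
\end{equation}

\emph{Step 2: fixed cylinder.} For $1\leq s\leq2$, the values of $J$ on $w_s$ and on $\tilde w_s$ differ by $O(\eps^3)$. We have
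\[
s\partial_s\tilde w_s=(y\cdot D_y+2T\partial_T-2)\tilde w_s,\qquad 2T\partial_T=2T\cL-2Ta_L:D_y^2-\tfrac1m\Delta_L .
\]
Insert this into $A$, $b$ and $B$. Against the Gaussian, $y\cdot D_y$ may be replaced by $\Delta_y$. Against $\varsigma$, the operator $-\frac1m\Delta_L$ acts as $0$ in $A$ and $b$, and as $1$ in $B$. Put $h=\eps^2+\eps R^{-1/2}$. Using \eqref{Qp}, \eqref{source} and \eqref{high} we find
\begin{gather*}
s\partial_sA(\tilde w_s)=-2A\bar aA+o(\eps^2)+O(\eps R^{-1/2}),\\
s\partial_sb(\tilde w_s)=-b(\tilde w_s)+O(h),\qquad s\partial_sB(\tilde w_s)=O(h).
\end{gather*}
Integrate from $s=1$ to $s=2$.

\emph{Step 3: adapted cylinder.} The values of $\mathsf c$ and $\beta$ on $w_2$ are $O(\eps)$. We remove them by translating $Z$ in $L^\perp$ and adding a constant, both of size $O(\eps)$. This changes $b$ and $B$ by $O(\eps^2)$. It changes $A$ only by $o(\eps^2)$, because $D_y^2p$ is constant. The adapted cylinder of $V_2$ is then within $O(h)$ of the translated one, and \eqref{frame} completes the proof.
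\end{proof}

Let $V$ be a solution below level $R^2/2$ that is $\delta$-cylindrical up to scale $R$. For $1\leq2^j\leq R$ write $V^j=V_{2^j}$. Let $Z^j$ be its adapted cylinder, $q^j=(b^j,A^j)$ its data, and
\[
D=\sup_j\|V^j-Z^j\|\leq C\delta.
\]
We say that the index $j$ is \emph{$\eta$-linear} if $\|V^j-Z^j-p\|\leq\eta D$ for some $p\in\cP(Z^j)$ with $A(p)\geq0$.

\begin{lemma}[linear scales]\label{lem_scales}
Given $\eta>0$, the index $j$ is $\eta$-linear provided that $\delta$ is small and $R/2^j$ is large.
\end{lemma}

\begin{proof}
We have $\|(Z^i)_2-Z^{i+1}\|\leq CD$, and differences of cylinders grow at most quadratically. Summing over dyadic scales gives
\[
\sup_{|x|\geq\ell}|x|^{-d}|V^j-Z^j|\leq CD\,\ell^{2-d}\log\ell\qquad(2\leq\ell\leq R/2^j).
\]
So the convergence in Proposition \ref{prop_lin} (linearization), applied with $\eps_i=D$, also holds in $\|\cdot\|$.
\end{proof}

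\begin{theorem}[a priori estimate]\label{thm_apriori}
There is an $\eta>0$ such that for small $\delta$ the following holds. If all indices are $\eta$-linear, then $D\leq C|q^0|$. If moreover $Z^0$ is centered, then $V$ is $C|q^0|$-cylindrical up to scale $R$. In particular, this applies to every $\delta$-cylindrical $V\in\cS$.
\end{theorem}

\begin{proof}
By $\eta$-linearity and \eqref{frame},
\begin{gather}
\|V^j-Z^j\|\leq C|q^j|+C\eta D,\qquad A^j\geq-C\eta D,\label{crude1}\\
|b^{j+1}-b^j/2|+|\tr A^{j+1}-\tr A^j|\leq C(\eta+\delta)D .\label{crude2}
\end{gather}
Let $\theta>0$ be small. Choose $R_0$ large and $\delta$ small, and apply \eqref{stepA} with $\eps=D$ for those $j$ with $R/2^j\geq R_0$. Apart from the terms $CD(R/2^j)^{-1/2}$, whose sum is at most $\theta D$, the trace can then increase only while it is below $\theta D$, and only by at most $\theta D$ in one step. For the remaining indices, of which there are at most $\log_2R_0+1$, we use \eqref{crude2} with $\eta$ and $\delta$ small. Altogether,
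\[
\tr A^j\leq C|q^0|+C\theta D,\qquad|b^j|\leq|q^0|+C\theta D .
\]
By \eqref{crude1} we get $D\leq C|q^0|+C\theta D$, and the last term can be absorbed.

Finally, the offset $(x_0,t_0)$ of $Z^{j+1}$ is at most half that of $Z^j$, up to an error $CD$. This gives the second assertion. The third follows from Lemma \ref{lem_scales} (linear scales).
\end{proof}

\begin{corollary}[tangent flow]\label{cor_tangent}
If $U\in\cS$ is $\delta$-cylindrical with $\delta$ small, then $U_\rho$ converges to an element of $\cZ_k$ as $\rho\to\infty$.
\end{corollary}

\begin{proof}
Applying Theorem \ref{thm_apriori} (a priori estimate) to $U^j$ gives $\|U^j-Z^j\|\leq C|q^j|$. So we may take $\eps=C|q^j|$ and $R=\infty$ in Proposition \ref{prop_step} (Riccati step). Then the nonnegative quantity $\tr A^j+|b^j|^2$ drops by at least $c|q^j|^2$ in each step. Hence $\sum|q^j|^2<\infty$, and the axes converge by \eqref{stepb}. The limit is centered, since the $1$-jet of $U_\rho$ at $0$ tends to zero.
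\end{proof}

\begin{proposition}[affine directions]\label{prop_affine}
Let $U\in\cS$ be $\delta$-cylindrical with $\delta$ small, and let $(L,A,b)$ be its data. Let $E$ be the set of $e\in\R^{n+1}$ for which $U(\cdot+e)-U$ is constant. Then $E=\ker A\subset L$, and $U(x+e)=U(x)+b\cdot e$ for $e\in E$. On $E^\perp$ the function $U$ grows superlinearly.
\end{proposition}

\begin{proof}
A finite convex function that is affine on one line is affine, with the same slope, on all parallel lines. So $E$ is a subspace, and it contains $\ker A$. Conversely, let $e=e'+e''\in E$ with $e'\in L$ and $e''\perp L$. Since $B=0$ and $\int\nu/\gamma\,d\varsigma=0$,
\[
0=\int\partial_eU\,\frac\nu\gamma\,d\mu=\int\partial_{e''}U\,\frac\nu\gamma\,d\mu .
\]
The right hand side is a small perturbation of the injective map $e''\mapsto\int\partial_{e''}Z_L\,\frac\nu\gamma\,d\mu$. So $e\in L$, and then $Ae=0$ and $\partial_eU=b\cdot e$.

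By convexity, $\lim_{s\to\infty}U(se)/s=\sup_x(U(x+e)-U(x))$. It remains to show that $e\in E$ whenever this number is finite. Call it $s_0$, and put $v=U-U(\cdot+e)+s_0$. Then $\inf v=0$ and $v\leq C(1+|x|)$. Suppose $v\not\equiv0$, and put $\omega(\rho)=\sup_{B_\rho}v$. Let $\rho_i$ maximize $\rho^{-3/2}\omega(\rho)$ on $[i,\infty)$. Then
\[
0\leq v(\rho_ix)/\omega(\rho_i)\leq(1+|x|)^{3/2}.
\]
By Corollary \ref{cor_tangent} (tangent flow) and Proposition \ref{prop_lin} (linearization), these functions subconverge locally uniformly to a nonnegative mode of degree at most one. Such a mode is constant, and here it equals $1$. Thus $\inf_{B_{\rho_i}}v\geq\omega(\rho_i)/2$ along a subsequence, contradicting $\inf v=0$.
\end{proof}

\section{Existence}\label{sec_exist}

In this section, we realize all small data by limits of compact flows. We may assume $k\geq1$.

First we need convex initial data that match the modes \eqref{modes}. Let $\Psi_A$ be $T\psi_A(\nu)$ multiplied by a fixed $0$-homogeneous cutoff that vanishes near $L$ and equals $1$ near $\{y=0\}$. For small $q=(b,A)$ with $A>0$, put
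\[
P(x)=\min_{y\in L}\Big(b\cdot y+\tfrac12A(y,y)+\Big(\frac{(\gamma^\circ)^2}{2m}+\Psi_A\Big)(x-y)\Big).
\]
The last summand is uniformly convex. So $P$ is convex and $C^{1,1}$, and $\{P\leq1\}$ is a smooth compact body. Expanding around the minimizer for $q=0$ gives
\begin{equation}\label{Pexp}
P=Z_L+p_q+O\big(|q|^2(1+|x|)^2\big),\qquad p_q=b\cdot y+\tfrac12A(y,y)+T\psi_A\in\cP.
\end{equation}
Let $V_{L,q}$ equal $P$ on $\{P\geq1\}$. Inside, let it be the arrival time of the flow that starts from $\{P\leq1\}$ at time $-1$. By comparison with dilates, it depends continuously on $(L,q)$.

\begin{lemma}[initial layer]\label{lem_layer}
As $q\to0$, we have $\|V_{L,q}-Z_L-p_q\|=o(|q|)$.
\end{lemma}

\begin{proof}
Write $V=V_{L,q}$ and $\Omega=\{P<1\}$. By stability of the level set flow, $V\to Z_L$ locally uniformly. On $\Omega$ the function $\sqrt{1-V}$ is concave, and it is at most $1+o(1)$ on a fixed ball around $0$. Hence $1\geq V\geq-C-o(1)|x|^2$ on $\Omega$. Also $Z_L\leq C+o(1)|x|^2$ on $\Omega$ by \eqref{Pexp}. So $\eps=\|V-Z_L\|+|q|$ tends to zero.

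For $|x_0|=\ell\geq1$, apply Theorem \ref{thm_noncon} (nonconcentration) on $\Omega\cap B_{2\ell}(x_0)$. Here $M/\ell+\omega/\ell^2\leq C/\ell+o(1)$, and we get
\begin{equation}\label{tail}
|V-Z_L|(x_0)\leq C|q|\ell^2+(C/\ell+o(1))\,\eps\ell^d .
\end{equation}
Lemma \ref{lem_off} (away from the axis) extends up to the initial time, by the boundary Schauder estimates. So away from $L$ the functions $(V-Z_L)/\eps$ subconverge to a function $w$ that solves $\cL w=0$ for $T<1$ and equals $p=\lim p_q/\eps$ for $T\geq1$. By \eqref{maxp} we have $w=p$. The convergence is locally uniform near $L$ as in Proposition \ref{prop_lin} (linearization), and it holds in $\|\cdot\|$ by \eqref{tail}. Thus $\|V-Z_L-p_q\|=o(\eps)$. This forces $\eps\leq C|q|$, and the assertion follows.
\end{proof}

\begin{theorem}[existence]\label{thm_exist}
For small $\delta$ there is an $\eps_0>0$ with the following property. For every $k$-plane $L_0$ and every $q_0=(b_0,A_0)$ with $A_0\geq0$ and $|q_0|<\eps_0$, there is a $\delta$-cylindrical $U\in\cS$ with adapted cylinder $Z_{L_0}$ and $q(U)=q_0$.
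\end{theorem}

\begin{proof}
By compactness we may assume $A_0>0$. Let $\mathcal D$ be the manifold of parameters $\xi=(L,x_0,t_0,b,A)$ with $x_0\in L^\perp$, $A>0$ and $|x_0|+|t_0|+|q|<\delta_1$. Its dimension equals that of $\cP$. For $R\geq1$ put
\[
V^{\xi,R}=\big(V_{L,q}(\cdot-x_0)+t_0\big)_{1/R},
\]
which is a solution below level $R^2/2$. Call $(\xi,R)$ \emph{admissible} if $\|V^{\xi,R}-Z_{L_0}\|<\delta$ and $\dist(V^{\xi,R}_\rho,\cZ_k)<\delta$ for $1\leq\rho\leq R$. This is an open condition. We count modulo $2$ the admissible solutions $\xi$ of
\begin{equation}\label{target}
J(V^{\xi,R}-Z_{L_0})=(0,0,0,b_0,A_0).
\end{equation}

We choose the constants in the order $1\gg\delta_1\gg\delta\gg\eps_0$. By Lemma \ref{lem_layer} (initial layer), admissibility forces $|x_0|+|t_0|+|q|\leq C\delta<\delta_1$. The same lemma shows that $D\geq c|q|$, and that the indices with bounded $R/2^j$ are $\eta$-linear. The other indices are covered by Lemma \ref{lem_scales} (linear scales). So Theorem \ref{thm_apriori} (a priori estimate) applies, and admissible solutions of \eqref{target} satisfy the admissibility inequalities with $C|q_0|$ in place of $\delta$.

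Hence, for bounded $R$, compactness of the solution set can only fail through a degeneration of $A$. This cannot happen if some sublevel set of $V^{\xi,R}$, below the initial level, lies in a fixed ball and contains a fixed ball. Indeed, (F1) then bounds the diameter of the initial body in terms of $R$ and these balls, and so it bounds $A$ from below.

First take $q_0=(0,\eps I)$ with $\eps=\eps_0/2k$. For $R=1$, Lemma \ref{lem_layer} shows that the left hand side of \eqref{target} is a linear isomorphism up to $o(|\xi|)$, in coordinates centered at $Z_{L_0}$. All solutions lie within a small multiple of $\eps$ of the solution of the linear equation, which is at distance comparable to $\eps$ from $\partial\mathcal D$. So the degree is one.

For any $R$, the $\eta$-linearity of $j=0$ shows that a solution $V$ of \eqref{target} is within $C\eta\eps$ of $Z_{L_0}+p$. Here $p$ is a mode of size $O(\eps)$ with $A(p)=\eps I$, $b(p)=0$ and $B(p)=0$. Hence $V\geq V(0)+2c\eps$ on $\partial B_1$. So $\{V\leq V(0)+c\eps\}$ lies in $B_1$, and by Lemma \ref{lem_conc} (concavity) it contains a fixed ball. By homotopy invariance the degree is one for every $R$.

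Now let the right hand side of \eqref{target} vary on the segment from $(0,\eps I)$ to the given $q_0$. Consider admissible solutions with $R\to\infty$. They are bounded by $C(1+|x|^2)$ on $B_R$. By Lemma \ref{lem_conc} they subconverge to a $\delta$-cylindrical $U\in\cS$ whose data lie on the segment. By Proposition \ref{prop_affine} (affine directions), $U$ has compact sublevel sets. So for large $R$ the sets $\{V^{\xi,R}\leq1\}$ are uniformly bounded, and they contain a fixed ball. Thus the degree is one for the given $q_0$ and all large $R$. Letting $R\to\infty$ produces $U$.
\end{proof}

\section{Conclusion of the classification}\label{sec_concl}

In this final section, we choose a good center and prove the results of the introduction.

\begin{lemma}[centering]\label{lem_center}
If $U\in\cS$ and $\dist(U_\rho,\cZ_k)\to0$ as $\rho\to\infty$, then after scaling and space-time translation $U$ is $\delta$-cylindrical, its adapted cylinder is centered, $|q(U)|<\eps_0$, and $Ab=0$.
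\end{lemma}

\begin{proof}
Fix a small $\eps_1<\eps_0$. Let $\Sigma$ be the set of $x$ such that $U(x+\cdot)$, after adding a constant, is $\delta$-cylindrical with centered adapted cylinder and $|q|\leq\eps_1$. After replacing $U$ by $U_\rho$ with $\rho$ large, $\Sigma$ contains a point where $|q|\ll\eps_1$. The gradient of $U$ is bounded on $\Sigma$. So by Proposition \ref{prop_affine} (affine directions), $\Sigma$ is compact modulo $E$.

Decompose $b=b_E+b^\perp$ with respect to $E$, and note that $b_E$ does not depend on $x$. Minimize $\tr A+C_1|b^\perp|$ over $\Sigma$, where $C_1$ is large. At a minimum point $x$ we have $|q|<\eps_1$. By Theorem \ref{thm_apriori} (a priori estimate), the other inequality defining $\Sigma$ is strict as well.

Suppose $b^\perp\neq0$, and choose $e\in L$ with $Ae=-b^\perp$. Let $v_s=U(x+se+\cdot)-U(x+\cdot)$, with a constant added so that $\mathsf c(v_s)=0$. Then $b(v_s)=-sb^\perp+o(s)$, and $\beta(v_s)=o(s)$ because $B=0$. By \eqref{uniq2} we get $\|v_s\|\leq Cs|b^\perp|$ for small $s>0$. So the adapted cylinder moves by $O(s|b^\perp|)$, and recentering it gives a new point of $\Sigma$. By \eqref{frame}, at this point $\tr A$ has increased by at most $Cs|b^\perp|$, while $b$ has changed by $-sb^\perp+O(\eps_1s|b^\perp|)$. For large $C_1$ this contradicts minimality. Hence $b\in E=\ker A$.
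\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_cyl}]
For (1), existence is Theorem \ref{thm_exist}. Uniqueness and Lipschitz dependence follow from Theorem \ref{thm_uniq} (uniqueness estimate) and the smooth dependence of $J$ on $L$. Noncollapsing is Proposition \ref{prop_hess} (Hessian bound), and the tangent flow is given by Corollary \ref{cor_tangent}.

Assertion (2) follows from Lemma \ref{lem_growth} (quadratic growth) and Lemma \ref{lem_center} (centering).

For (3), if $q=0$ then $U=Z_L$ by uniqueness. In general, by Proposition \ref{prop_affine} (affine directions), $U$ is the sum of $b\cdot x$ and a function on $(\ker A)^\perp$ with compact sublevel sets. This gives the remaining two cases.
\end{proof}

Corollary \ref{cor_bubble} follows from Theorem \ref{thm_cyl} and Lemma \ref{lem_planar} (planar cross-sections).

\begin{proof}[Proof of Theorem \ref{thm_main}]
Near the ball, $W$ is $k$-stable for every $k$, and the threshold $\delta$ can be chosen uniformly. Let $U$ be the arrival time, which lies in $\cS$ by Lemma \ref{lem_growth} (quadratic growth). Put $\cZ=\bigcup_k\cZ_k$, and let $\Theta(U)$ be the Gaussian area of $\{U=1\}$.

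Suppose for a moment that $W$ is the ball, $U(0)=0$ and $DU(0)=0$. Huisken's monotonicity formula \cite{Hui} gives $\Theta(U_2)\geq\Theta(U)$. If equality holds, then the flow is a convex shrinker for $-4\leq t\leq-1$, hence a round cylinder by \cite{Hui,CM}. It then splits off the axis for all times. Since closed flows are analytic in time, it follows that $U\in\cZ$.

Return to general $W$ and $U$, and put $\theta_j=\Theta(U_{2^j})$. This sequence is bounded. By compactness, for every $\delta'>0$ there is a $c(\delta')>0$ with the following property. If $W$ is close enough to the ball and $j$ is large, then
\begin{equation}\label{almost}
\dist(U_{2^j},\cZ)\geq\delta'\quad\Longrightarrow\quad\theta_{j+1}\geq\theta_j+c(\delta').
\end{equation}
Otherwise $\theta_j$ and $\theta_{j+1}$ lie in the same one of finitely many disjoint intervals around the Gaussian areas of the round cylinders. The length of these intervals tends to zero with $\delta'$.

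Fix $\delta''\ll\delta$, and choose $\delta'$ so that this length is less than $c(\delta'')$. The sequence $\theta_j$ can decrease only within one interval, and outside the intervals it increases by a definite amount. So it eventually stays in a single interval. Applying \eqref{almost} with $\delta''$ shows that $\dist(U_{2^j},\cZ)<\delta''$ for large $j$.

By continuity in the scale, $U_\rho$ is $\delta$-cylindrical for some fixed $k$ and large $\rho$. By Corollary \ref{cor_tangent} (tangent flow) the flow is asymptotically $k$-cylindrical, and Theorem \ref{thm_cyl} applies.
\end{proof}

\end{document}
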